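\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{construction}{Construction}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\Hs}{H_{\mathrm{sph}}}
\newcommand{\Hp}{H_{\mathrm{poly}}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\title{Long triangulated spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The dual graph of a triangulated sphere with $n$ vertices has diameter at most
$n^{O(\log n)}$ (Kalai--Kleitman), while the best examples in the literature
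have diameter about $1.11\,n$ (Criado--Santos). We construct, for every large
$n$, a PL sphere with $n$ vertices and diameter at least $n^{17/16}$. Hence
spheres can exceed the Hirsch bound by a polynomial factor, and they satisfy no
linear or almost linear diameter bound.

The main step is an operation that turns a sphere into a longer one, following
an arrangement of arcs in the $2$-sphere in which any two arcs meet at most
once. We apply it to an arrangement of $128$ arcs having two regions that are
$176$ crossings apart.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{diameter} of a pure simplicial complex is that of its dual graph, in
which two facets are adjacent when they share a ridge. Let $\Hs(n,d)$ be the
largest diameter of a simplicial $(d-1)$-sphere with $n$ vertices, and let
$\Hp(n,d)\le \Hs(n,d)$ be the same maximum taken over boundaries of simplicial
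$d$-polytopes. Hirsch's conjecture was the inequality $\Hp(n,d)\le n-d$. Mani
and Walkup~\cite{MW} found a sphere on $24$ vertices that violates this bound,
and Santos~\cite{S12} found a polytope that does. The order of growth of both
functions is unknown. The upper bounds $O(2^dn)$ of Larman~\cite{La} and
$n^{O(\log d)}$ of Kalai and Kleitman~\cite{KK} hold for spheres, and in fact
for all \emph{normal} complexes, those in which the star of every face has a
connected dual graph~\cite{EHRR,S13}. The best published lower bounds, valid for
$d$ large and $n\gg d$, are
\[
\Hp(n,d)\gtrsim 1.05\,(n-d),\qquad \Hs(n,d)\gtrsim 1.11\,(n-d),
\]
due to Matschke, Santos and Weibel~\cite{MSW} and to Criado and
Santos~\cite{CS22}, respectively.

This leaves room for a \emph{linear Hirsch conjecture}, that is, a bound $Cn$
with $C$ independent of the dimension (see~\cite{Kim}). In his survey,
Santos~\cite{S13} asks for the maximum diameter of spheres and regards even the
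construction of a normal complex of diameter above $2n$ as a very ambitious
goal. For a recent account of the problem see~\cite{BM}. Superlinear lower
bounds have been published for objects with much less structure. Eisenbrand,
H\"ahnle, Razborov and Rothvo\ss~\cite{EHRR} obtained $\Omega(n^2/\log n)$ for
connected layer families, and Bogart and Kim~\cite{BK} obtained a superlinear
bound for a restricted class of subset partition graphs. In these abstractions
the graph is not the dual graph of a complex. Pseudomanifolds can have very
large diameter~\cite{CS17}, but the examples are not normal.

Our main result is that spheres violate every linear bound, and do so by a
polynomial factor.

\begin{theorem}[Theorem~\ref{thm:long}]\label{thm:intro}
For all sufficiently large $n$ there is a PL sphere with $n$ vertices, of
dimension $O(n^{1/7})$, whose diameter is at least $n^{17/16}$.
\end{theorem}

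The same holds in the setting of the $d$-step conjecture of Klee and
Walkup~\cite{KW}, where the Hirsch bound equals $d$.

\begin{corollary}[Corollary~\ref{cor:dstep}]
For all sufficiently large $d$ we have $\Hs(2d,d)\ge d^{17/16}$.
\end{corollary}

Joins and connected sums, the usual ways of enlarging an example, essentially
add up both the diameters and the numbers of vertices. We need an operation
that multiplies the ratio between the two. It starts from a sphere $X$ with $n$
vertices and diameter $t$, and from an arrangement of $r$ arcs in the
$2$-sphere, any two of which meet at most once.
\begin{itemize}
\item Assign a copy $X_a$ of $X$ to every arc $a$.
\item Where $a$ crosses $b$, place the join $X_a*X_b$. Where $a$ and $b$ share
an endpoint, place a sphere that contains a cylinder from $X_a$ to $X_b$.
\item Glue these blocks along the arcs, so that all blocks on $a$ use the same
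copy of the vertices of $X_a$. Since no two arcs meet twice, the result is a
simplicial manifold. It has roughly $rn$ vertices, and every passage from one
side of an arc to the other costs $t$ steps.
\item Make this manifold into a sphere by one surgery for each region but one.
The number of vertices spent on this is polynomial in the dimension and does not
depend on $n$.
\end{itemize}

Call \emph{depth} of the arrangement the largest number of crossings needed to
travel between two of its regions. (The precise definitions are in
Section~\ref{sec:general}.) We obtain:

\begin{theorem}[Theorem~\ref{thm:general}]
For every arrangement with $r$ arcs and depth $k$ there is a constant $C$ with
the following property. If there is a PL $m$-sphere, $m\ge2$, with $n$ vertices
and diameter $t$, then there is a PL $(2m+1)$-sphere with at most $rn+Cm^4$
vertices and diameter at least $kt$.
\end{theorem}

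For straight segments in the plane the depth is at most $r$. Curved arcs do
better, and Theorem~\ref{thm:intro} follows by iteration from the next
statement.

\begin{proposition}[Proposition~\ref{prop:arr}]
There is an arrangement with $128$ arcs and depth at least $176$.
\end{proposition}

Several ingredients have precedents. Forcing a path to meet the same vertices
twice, in different combinations, is the mechanism of the Mani--Walkup
sphere~\cite{MW}. We picture a join as a rectangle whose sides are its two
factors, and modify it using few new vertices; Nevo, Santos and
Wilson~\cite{NSW} do this with the join of two paths. The gluing is Walkup's
handle addition~\cite{W}, and the surgery uses the projectivities of
Joswig~\cite{J}.

We do not know whether spheres as in Theorem~\ref{thm:intro} can be polytopal,
or even shellable. They cannot be flag, by the theorem of Adiprasito and
Benedetti~\cite{AB}. We have not tried to optimize the exponent. Our result does
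not decide whether $\Hs(n,d)$ is bounded by some polynomial.

\section{Preliminaries}\label{sec:prelim}

We refer to~\cite{RS} for PL topology and to~\cite{DRS} for regular, pulling and
staircase triangulations. Simplices are identified with their vertex sets, $*$
denotes the join, and $\partial\sigma$ is the complex of proper subsets of
$\sigma$. A \emph{PL sphere} is a simplicial complex PL homeomorphic to the
boundary of a simplex. By a \emph{manifold} we mean a finite simplicial complex,
not necessarily connected, whose vertex links are PL spheres of the same
dimension. In a manifold, any two facets containing a vertex $z$ are connected
by a dual path whose ridges all contain $z$.

A \emph{level function} on a pure complex assigns a real number to each facet,
so that the levels of adjacent facets differ by at most $1$. The diameter is at
least the difference of any two levels. A subdivision \emph{inherits} a level
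function: each new facet gets the level of the old facet containing it. Since
the distance to a fixed facet is a level function, subdividing never decreases
the diameter.

Let $q,q'$ be vertices of a manifold, with links $L,L'$, and let an isomorphism
$L\to L'$ be given. Suppose that
\begin{enumerate}
\item[(H1)] $L$ and $L'$ are induced subcomplexes, and
\item[(H2)] every face that meets $L$ is disjoint from every face that meets
$L'$.
\end{enumerate}
Delete $q$ and $q'$, and identify corresponding vertices of $L$ and $L'$. If two
different faces become equal, then by (H2) one has all its vertices in $L$ and
the other in $L'$. By (H1) they are corresponding faces of $L$ and $L'$. So the
resulting simplicial complex is the manifold obtained by removing the two open
stars and gluing their boundaries. This is a \emph{handle addition}~\cite{W}.

To recognize spheres we use the following consequence of the PL $h$-cobordism
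theorem~\cite{RS}.

\begin{lemma}\label{lem:ball}
If a compact contractible PL manifold $H$ of dimension at least $6$ is built
from handles of index at most $2$, then $\partial H$ is PL homeomorphic to a
sphere.
\end{lemma}

\begin{proof}
In the dual decomposition, $H$ is obtained from a collar of $\partial H$ by
adding handles of index at least $4$. Hence $\partial H$ is connected and simply
connected. Removing an interior ball from $H$ leaves a simply connected
$h$-cobordism between $\partial H$ and a sphere, and this is a product.
\end{proof}

\section{Gluing spheres along an arrangement of arcs}\label{sec:general}

\begin{definition}
An \emph{arrangement} is a finite set $\A$ of simple polygonal arcs in $\Sph^2$,
with connected union, such that:
\begin{enumerate}
\item no point lies on three arcs;
\item every endpoint of an arc is also an endpoint of another arc, and is called
a \emph{joint};
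\item two arcs have at most one common point, which is either a joint or a
transversal \emph{crossing}.
\end{enumerate}
\end{definition}

The joints and crossings are the \emph{nodes} of a connected simple graph $G$
embedded in $\Sph^2$, in which every arc is a path. The faces of this embedding
are the \emph{regions}. There are two \emph{corners} at a joint and four at a
crossing; each corner lies between two edges and belongs to one region.

The arcs concatenate into closed curves. We orient these curves, so that each
arc has a left side, called side $0$, and a right side, called side $1$. For an
edge $e$ of $G$, let $e^i$ be the region on side $i$ of $e$. No edge is a
bridge, so $e^0\ne e^1$.

A \emph{height function} is an integer function $h$ on the regions with
$|h(e^0)-h(e^1)|\le1$ for all $e$. The \emph{depth} of $\A$ is the largest value
of $\max h-\min h$ over all height functions. It equals the diameter of the
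planar dual of $G$.

In this section we fix an arrangement $\A$ with $r$ arcs and a height function
$h$. Constants in $O(\cdot)$ depend only on $\A$. We also fix a PL $m$-sphere
$X$, $m\ge2$, with $n$ vertices and diameter $t$, and two facets
$\sigma^0,\sigma^1$ of $X$ at distance $t$. Let
$T=X\setminus\{\sigma^0,\sigma^1\}$, where only these two faces are removed. For
new vertices $z^0,z^1$ let
\[
X[z^0,z^1]=T\cup(z^0*\partial\sigma^0)\cup(z^1*\partial\sigma^1)
\]
be the stellar subdivision of $X$ at $\sigma^0$ and $\sigma^1$.

For a facet $F$ of $X$ put $\lambda(F)=\dist(\sigma^0,F)/t\in[0,1]$. We extend
this to $X[z^0,z^1]$ by setting $\lambda(F)=i$ if $z^i\in F$. For every edge $e$
of $G$,
\[
\Lambda_e(F)=t\,\bigl((1-\lambda(F))\,h(e^0)+\lambda(F)\,h(e^1)\bigr)
\]
is a level function on $X[z^0,z^1]$. Finally, for each arc $a$ we write $X_a$,
$T_a$, $\sigma_a^i$ for copies of $X$, $T$, $\sigma^i$ on a vertex set $V_a$.

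\subsection{The blocks}

In a PL $(2m+1)$-sphere, a \emph{socket} for the arc $a$ is an $m$-dimensional
face whose link has the form $X_a[z^0,z^1]$. The vertices $z^0,z^1$ are its
\emph{poles}. Sockets will be assigned to the edges at a node, and we say that
the pole $z^i$ of the socket of $e$ \emph{faces} the corner on side $i$ of $e$.

\begin{lemma}\label{lem:sockets}
Let $v$ be a node, lying on the arcs $a$ and $b$. There is a PL
$(2m+1)$-sphere $S_v$ on $V_a\cup V_b$ and $O(m)$ further vertices, together
with a level function and, for each edge $e$ at $v$, a socket $\tau_e$ for the
arc containing $e$, such that:
\begin{enumerate}
\item No facet contains two of these sockets. The faces contained in $V_a$ are
those of $T_a$ and possibly some of the sockets, and likewise for $b$.
\item For each facet $F$ of $\lk\tau_e$, the level of $F\cup\tau_e$ is
$\Lambda_e(F)$.
\item The two poles that face a corner $c$ are equal or adjacent. Let
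$\mathcal F_c$ be the set of facets containing at least one of them. All facets
in $\mathcal F_c$ have level $t\,h(f)$, where $f$ is the region of $c$. There
are $O(m^3)$ of them, and only $O(m)$ contain a socket. The sets $\mathcal F_c$
of different corners are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $v$ is a crossing. Let $f^{ij}$ be the region of the corner
on side $i$ of $a$ and side $j$ of $b$. Write $\lambda_0=1-\lambda$ and
$\lambda_1=\lambda$, and give the facet $F\cup F'$ of $X_a*X_b$ the level
\[
t\sum_{i,j\in\{0,1\}}\lambda_i(F)\,\lambda_j(F')\,h(f^{ij}).
\]
A step in the dual graph changes one of $\lambda(F),\lambda(F')$ by at most
$1/t$ and fixes the other. Since $|h(f^{0j})-h(f^{1j})|\le1$ and
$|h(f^{i0})-h(f^{i1})|\le1$, this is a level function.

Let $S_v$ be obtained by stellarly subdividing each of the four facets
$\sigma_a^i\cup\sigma_b^j$ with a new vertex $z^{ij}$, with the inherited
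levels. In $S_v$,
\[
\lk\sigma_b^j=X_a[z^{0j},z^{1j}],\qquad \lk\sigma_a^i=X_b[z^{i0},z^{i1}].
\]
We take $\sigma_b^j$ as the socket of the edge of $a$ that lies on side $j$ of
$b$, and $\sigma_a^i$ as the socket of the edge of $b$ that lies on side $i$ of
$a$. Properties (1) and (2) are immediate. Both poles facing the corner $(i,j)$
equal $z^{ij}$. This vertex lies in $2m+2$ facets, all of level $t\,h(f^{ij})$,
which gives (3).

Suppose now that $v$ is a joint. Its two edges $e\subset a$ and $e'\subset b$
have the same region on each side, so $\Lambda_e=\Lambda_{e'}$. Take a staircase
triangulation of $X[z^0,z^1]\times[0,1]$, which uses no new vertices. Label its
two ends as $X_a[z_a^0,z_a^1]$ and $X_b[z_b^0,z_b^1]$, and cone them off with
new vertices $u_a$ and $u_b$. This gives a PL $(m+1)$-sphere $Y$. Let $\rho$ be
a set of $m+1$ new vertices and put
\[
S_v=Y*\partial\rho .
\]
Each facet of $Y$ lies in a prism $F\times[0,1]$ or is a cone over an end of
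such a prism, for a unique facet $F$ of $X[z^0,z^1]$. Adjacent facets of $Y$
give equal or adjacent facets $F$. We assign the level $\Lambda_e(F)$ to this
facet of $Y$ and to its joins with the facets of $\partial\rho$, and get a level
function on $S_v$.

Fix a facet $\rho'$ of $\partial\rho$ and let $\tau_e=\rho'\cup\{u_a\}$ and
$\tau_{e'}=\rho'\cup\{u_b\}$. Their links are the two ends of the cylinder, and
(1) and (2) hold. The poles facing the corner on side $i$ are the adjacent
vertices $z_a^i$ and $z_b^i$. A facet containing one of them comes from one of
the $m+1$ facets $F$ that contain $z^i$. Each such $F$ gives $(m+3)(m+1)$ facets
of $S_v$, two of which contain a socket. This proves (3).
\end{proof}

We now create, inside each socket, a vertex whose link is suitable for a handle
addition.

\begin{construction}\label{con:block}
Let $\tau=\{x_0,\dots,x_m\}$ be a socket with link $X_a[z^0,z^1]$. For
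$s=0,\dots,m$ in turn, stellarly subdivide the face
$\{y_0,\dots,y_{s-1},x_s,\dots,x_m\}$ with a new vertex $y_s$. Then subdivide
$\omega=\{y_0,\dots,y_m\}$ with a new vertex $q$. At this point
$\lk q=X_a[z^0,z^1]*\partial\omega$. Finally, subdivide the edges $qz^0$ and
$qz^1$ with new vertices $p^0$ and $p^1$. Now
\begin{equation}\label{eq:links}
\lk q=X_a[p^0,p^1]*\partial\omega,\qquad
\lk p^i=\partial\{q,z^i\}*\partial\sigma_a^i*\partial\omega .
\end{equation}
We call $q$ a \emph{port}. Only faces containing $\tau$ have been subdivided,
each facet into $O(m^2)$ pieces.

By Lemma~\ref{lem:sockets}(1), this can be done independently at all the sockets
of $S_v$. The resulting sphere, with the inherited level function, is the
\emph{block} $B_v$.
\end{construction}

\begin{lemma}\label{lem:block}
Let $e$ be an edge at $v$, contained in the arc $a$. Let $q$ be its port in
$B_v$ and let $L=\lk q$.
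\begin{enumerate}
\item The subcomplex of $B_v$ induced on $V_a$ is $T_a$, and $L$ is an induced
subcomplex of $B_v$. No pole is a vertex of $L$.
\item Let $R=F\cup\omega'$ be a facet of $L$, where $F\in X_a[p^0,p^1]$ and
$\omega'\in\partial\omega$. The facet of $B_v$ that contains $R$ but not $q$ has
level $\Lambda_e(F)$. If $p^i\in F$, this facet is $R\cup\{z^i\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sockets are no longer faces, so the first claim follows from
Lemma~\ref{lem:sockets}(1). Let $\alpha$ be a face with all its vertices in $L$.
If some $p^i$ is in $\alpha$, then $\alpha\in L$ by the second formula
in~\eqref{eq:links}. Otherwise $\alpha$ is the union of a face of $T_a$ and a
proper subset of $\omega$, and again $\alpha\in L$. The claim about poles is
read off from the first formula in~\eqref{eq:links}.

For (2), let $\bar F$ be obtained from $F$ by replacing $p^i$ with $z^i$, if it
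occurs. The relative interior of $R$ lies in the interior of the facet
$\bar F\cup\tau_e$ of $S_v$. Hence both facets containing $R$ inherit the level
$\Lambda_e(F)$. The last claim follows from~\eqref{eq:links}.
\end{proof}

\subsection{Gluing the blocks}

\begin{construction}\label{con:glue}
Orient all blocks and take their disjoint union. At this stage each block has
its own copies of the sets $V_a$. An edge $e$ of $G$, contained in an arc $a$,
has a port in each of its two end blocks, and both links have the form
$X_a[p^0,p^1]*\partial\omega$. Delete the two ports and identify their links.
The identification is the identity on $V_a$, matches $p^i$ with $p^i$, and uses
a bijection between the two sets $\omega$. Composing this bijection with a
transposition if necessary, we make the identification reverse orientation.

Let $M$ be the result of doing this for all edges, one at a time. Let
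$L_e\subset M$ be the common image of the two links of $e$.
\end{construction}

\begin{lemma}\label{lem:glue}
$M$ is an orientable $(2m+1)$-dimensional manifold with $rn+O(m)$ vertices, and
the levels of the blocks form a level function on it. Moreover, $M$ is PL
homeomorphic to $\partial H$, where $H$ has a $0$-handle for each node of $G$
and a $1$-handle for each edge, attached according to $G$.
\end{lemma}

\begin{proof}
We check by induction that each step is a handle addition. Suppose that we are
about to treat the edge $e=vv'$ of the arc $a$, with links $L\subset B_v$ and
$L'\subset B_{v'}$. In the current complex, two blocks share a vertex only if
their nodes lie on a common arc and all edges of that arc between them have been
treated.

Consider a face with all its vertices in $L$. If it has a vertex outside $V_a$,
then it lies in $B_v$, because that vertex belongs to no other block yet. So it
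is in $L$ by Lemma~\ref{lem:block}(1). Otherwise it is a subset of $V_a$ in some
block on $a$, and so it is a face of $T_a\subset L$. The same applies to $L'$,
which proves (H1).

The edge $e$ splits the nodes on $a$ into two sets $U\ni v$ and $U'\ni v'$. A
face meeting $L$ lies in a block $B_u$ with $u\in U$, and a face meeting $L'$
lies in a block $B_{u'}$ with $u'\in U'$. \emph{Since two arcs meet at most
once}, $a$ is the only arc containing both $u$ and $u'$. As $e$ has not been
treated, $B_u$ and $B_{u'}$ share no vertex. This proves (H2).

So $M$ is a manifold, and it is orientable by the choice of the identifications.
All copies of each $V_a$ end up identified, which gives the number of vertices.
Two adjacent facets of $M$ either are adjacent in one block or meet in a facet
of some $L_e$. In the second case they have the same level, by
Lemma~\ref{lem:block}(2).

For the last claim, remove from the disjoint union of the blocks only a small
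concentric copy of the open star of each port, and glue by the same maps. The
removed balls have disjoint closures, so the result is $\partial H$. For each
edge $e$, what remains of the two stars is a cylinder $L_e\times[-1,1]$, and $M$
is obtained by collapsing each cylinder onto $L_e$. Do these collapses in the
order used above. By what we just proved, when the turn of a cylinder comes its
two ends are disjoint embedded spheres, and they are bicollared. Thus each
collapse is homotopic to a PL homeomorphism.
\end{proof}

The handlebody $H$ deformation retracts onto a copy of $G$. We identify $M$ with
$\partial H$ by the homeomorphism of the previous proof.

\begin{lemma}\label{lem:cycles}
There are pairwise disjoint cycles $\gamma_f$ in the dual graph of $M$, one for
each region $f$, with the following properties. The length of $\gamma_f$ is
$O(m^3)$, all its facets have level $t\,h(f)$, and it is freely homotopic in $H$
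to the boundary walk of $f$.
\end{lemma}

\begin{proof}
For each edge $e$ and each $i\in\{0,1\}$ choose a facet $R_e^i$ of $L_e$ that
contains $p^i$. By Lemma~\ref{lem:block}(2), in each end block of $e$ the facet
of $M$ containing $R_e^i$ also contains the pole that faces the corner on side
$i$ of $e$.

Consider a corner $c$ at a node $v$, lying on side $i$ of $e$ and on side $i'$
of $e'$. The two poles facing $c$ are equal or adjacent. Their stars in $B_v$
contain no port, so they survive in $M$. Hence there is a simple dual path in
$B_v$ from the facet at $R_e^i$ to the facet at $R_{e'}^{i'}$, each of whose
ridges contains one of these poles. None of these ridges lies in the link of a
port. The facets of the path lie in facets of $\mathcal F_c$, so by
Lemma~\ref{lem:sockets}(3) there are $O(m^3)+O(m)\,O(m^2)$ of them and they have
the required level. Paths of different corners are disjoint.

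Let $\gamma_f$ be the concatenation of the paths of the corners of $f$. It
passes through the blocks and crosses the spheres $L_e$ exactly as the boundary
walk of $f$ passes through the nodes and edges of $G$. This gives the homotopy.
\end{proof}

\subsection{Surgery with few vertices}

A \emph{surgery} along a closed curve in a $D$-dimensional manifold replaces a
solid torus $\Sph^1\times\Delta^{D-1}$, whose core is homotopic to the curve,
with $\Delta^2\times\partial\Delta^{D-1}$. We will not need to control the
framing.

\begin{lemma}\label{lem:surgery}
Let $K$ be an orientable manifold of dimension $D\ge3$ with a level function.
Consider pairwise disjoint cycles in its dual graph, on each of which the level
is constant. One can do a surgery along each of them, and triangulate the
result, so that:
\begin{enumerate}
\item a cycle of length $\ell$ costs at most $D(\ell+4D+3)$ new vertices;
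\item the facets outside the cycles are unchanged, and giving each new facet the
level of its cycle yields a level function.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_1,\dots,F_\ell$ be one of the cycles and let $R_i=F_i\cap F_{i+1}$, with
indices modulo $\ell$. The only faces of $K$ that we modify are the $F_i$ and
the $R_i$. Therefore the cycles can be treated independently, and (2) is
automatic.

\emph{Step 1: removing the twist.} Write $R_{i-1}=F_i\setminus\{u\}$ and
$R_i=F_i\setminus\{v\}$. Let $\pi_i\colon R_{i-1}\to R_i$ send $v$ to $u$ and
fix the other vertices. If each $R_i$ is oriented as part of $\partial F_i$,
then every $\pi_i$ preserves orientation. So the projectivity
$\pi=\pi_\ell\circ\dots\circ\pi_1$ is an even permutation of $R_0$. We modify
the cycle to make $\pi$ the identity.

Stellarly subdivide $F_i$ with a new vertex $z$, and for $x\in F_i$ let
$F^x=(F_i\setminus\{x\})\cup\{z\}$. We use two ways of rerouting the cycle.
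\begin{enumerate}
\item[(A)] Replace $F_i$ with $F^u,F^v$. The successive maps are $v\mapsto z$
and $z\mapsto u$, and their composition is $\pi_i$.
\item[(B)] For distinct $w,w'\in F_i\setminus\{u,v\}$, replace $F_i$ with
$F^u,F^w,F^{w'},F^v$. The successive maps are $w\mapsto z$, $w'\mapsto u$,
$v\mapsto w$ and $z\mapsto w'$. Their composition is $\pi_i\circ(v\,w\,w')$.
\end{enumerate}
Let $v$ be the vertex of $R_0$ moved by $\pi_1$. Using (A) repeatedly, replace
$F_1$ with $D$ consecutive facets. Identify the ridges between them with $R_0$
by means of the maps along the cycle; then each of these facets moves the vertex
corresponding to $v$. Applying (B) to some of them multiplies $\pi$ by any
prescribed product of at most $D$ three-cycles through $v$. Every even
permutation is such a product: write it with at most $2D$ transpositions of the
form $(v\,x)$, and group these in consecutive pairs. So we may assume that $\pi$
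is the identity, at the cost of at most $2D$ new vertices and of increasing the
length to some $\ell'\le\ell+4D$.

\emph{Step 2: a solid torus of prisms.} Realize each $F_i$ as a regular simplex.
Let $R_i'$ be $R_i$ shrunk by a factor $1/2$ towards its barycenter, and let
$\Pi_i=\conv(R_{i-1}'\cup R_i')\subset F_i$. The reflection of $F_i$ that
exchanges $u$ and $v$ takes $R'_{i-1}$ to $R_i'$, and $R'_{i-1}$ lies strictly
on one side of the mirror. Hence $\Pi_i$ is combinatorially a prism, whose
lateral edges match the vertices of the two bases according to $\pi_i$. It meets
$\partial F_i$ only in these bases. Since $\pi$ is the identity,
$N=\bigcup_i\Pi_i$ is isomorphic to the product cell complex
$Z\times\Delta^{D-1}$, where $Z$ is a cycle of length $\ell'$.

Take the regular subdivision of $F_i$ given by height $0$ at the vertices of
$\Pi_i$ and height $1$ at those of $F_i$. It has $\Pi_i$ as a cell. The
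subdivisions of $F_i$ and $F_{i+1}$ agree on $R_i$, and no proper face of $F_i$
other than $R_{i-1}$ and $R_i$ is subdivided. We obtain a polytopal subdivision
of $K$ containing $N$ as a subcomplex, in which every cell meets $N$ in a single
(possibly empty) cell.

\emph{Step 3: the surgery.} Remove the interior of $N$ and glue in
$(o*Z)\times\partial\Delta^{D-1}$, where $o$ is a new point. This adds $D$
vertices. Every cell of the resulting complex, old or new, meets $\partial N$ in
a single (possibly empty) cell. It follows that any two cells meet in a common
face. Pulling the vertices in any order now gives a simplicial complex with no
further vertices, and leaves simplicial cells intact. In total we have added at
most $2D+D\ell'+D$ vertices.
\end{proof}

Putting the lemmas together gives the operation announced in the introduction.

\begin{theorem}\label{thm:general}
Let $\A$ be an arrangement with $r$ arcs and depth $k$. There is a constant
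$C=C(\A)$ such that, for every PL $m$-sphere $X$ with $m\ge2$, with $n$ vertices
and of diameter $t$, there is a PL $(2m+1)$-sphere $X'$ with at most $rn+Cm^4$
vertices and diameter at least $kt$.
\end{theorem}

\begin{proof}
Choose $h$ with $\max h-\min h=k$, and let $M$ be given by
Construction~\ref{con:glue}. Fix a region $f_0$. Apply Lemma~\ref{lem:surgery},
with $D=2m+1$, to the cycles $\gamma_f$ of Lemma~\ref{lem:cycles} with
$f\ne f_0$, and call the result $X'$. It has $rn+O(m^4)$ vertices. It has a
level function that takes the value $t\,h(f)$ for every region $f$, so its
diameter is at least $kt$.

By Lemma~\ref{lem:glue}, $X'$ is the boundary of the manifold $H'$ obtained by
attaching to $H$ a $2$-handle along each of the solid tori. By
Lemma~\ref{lem:cycles}, $H'$ is homotopy equivalent to $G$ with a $2$-cell
attached along the boundary walk of each region $f\ne f_0$. This cell complex is
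$\Sph^2\setminus f_0$, a connected planar polyhedron with connected complement,
and hence contractible. Since $\dim H'=2m+2\ge6$, Lemma~\ref{lem:ball} shows
that $X'$ is a PL sphere.
\end{proof}

\section{Long spheres}\label{sec:long}

\subsection{An arrangement whose depth exceeds its number of arcs}

We build the arrangement from two identical halves. Each half is grown by
repeatedly doubling its number of arcs, with the new arcs spiraling once around
the old ones.

\begin{definition}
Let $p\ge2$ be even. A \emph{$(p,\delta)$-disc} consists of $p$ simple polygonal
arcs in a closed disc and an integer height for each region, such that:
\begin{enumerate}
\item each arc meets the boundary circle exactly in one of its endpoints, which
lies on no other arc, and its other endpoint is a joint;
\item no point lies on three arcs, and two arcs have at most one common point,
which is a joint or a crossing;
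\item the heights of adjacent regions differ by at most $1$, and some region has
height $0$;
\item the $p$ \emph{gaps} into which the arcs cut the boundary circle have
heights $\delta$ and $\delta+1$, alternately.
\end{enumerate}
The gaps of height $\delta$ are \emph{low} and the others are \emph{high}. The
disc is \emph{loose} if, for each low gap, the two arcs that bound it are
disjoint.
\end{definition}

For example, two arcs forming a letter V, with heights $0$ and $1$ on its two
sides, make a $(2,0)$-disc.

\begin{construction}\label{con:ring}
Let a $(p,\delta)$-disc be given, together with real numbers
$\alpha,\beta\notin\Z+\frac12$ such that
\[
0<\alpha<\beta<\min\{\alpha+2,\ p+\tfrac12\}.
\]
Attach the annulus $(\R/p\Z)\times[0,1]$, with coordinates $(x,y)$, along its
circle $y=0$. Do it so that the arcs end at the half-integers and the low gaps
are centered at the even integers. Extend the $p$ old arcs vertically across the
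annulus. For each odd $i\in\Z/p\Z$ add two new arcs, with a joint at $(i,0)$:
the images of the segments in $\R\times[0,1]$ that go from $(i,0)$ to
$(i+\alpha,1)$ and to $(i+\beta,1)$.

Since $\alpha<\beta<\alpha+2$, two new arcs meet only if they share their joint.
Since $\beta<p+\frac12$, a new arc crosses each old arc at most once.

To define heights, work in the universal cover $\R\times[0,1]$. For a point not
on an arc, let $\xi$ be the integer nearest to its $x$-coordinate. Let $\eta=i$
if the point lies between the two segments starting at $(i,0)$, and let
$\eta=i+1$ if it lies between that pair of segments and the next pair to the
right. The difference $\xi-\eta$ is well defined on the annulus, and it changes
by one whenever an arc is crossed. We assign the height
\[
\delta+\dist(\xi-\eta,\,2p\Z).
\]
Just above a low gap $\xi-\eta=0$, and just above a high gap, on the two sides
of its joint, $\xi-\eta=\pm1$. So the new heights agree with the old ones along
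$y=0$.
\end{construction}

\begin{lemma}\label{lem:double}
If there is a $(p,\delta)$-disc, then for each integer $s$ with $1\le s\le p-1$
there is a $(2p,\delta+s)$-disc. If $s\le p-2$, it can be taken loose.
\end{lemma}

\begin{proof}
Use Construction~\ref{con:ring} with $\alpha=s$ and $\beta=s+1$. On the circle
$y=1$ the old arcs end at the half-integers and the new arcs at the integers. We
have $\eta=j-s-1$ just to the left of $(j,1)$ and $\eta=j-s$ just to its right.
So the gap $(j-\frac12,j)$ has height $\delta+s+1$ and the gap $(j,j+\frac12)$
has height $\delta+s$, as required.

The low gap $(j,j+\frac12)$ is bounded by the new arc ending at $j$ and the old
arc ending at $j+\frac12$. The old arcs crossed by this new arc are among those
at $j-\frac12,\dots,j-s-\frac12$. If $s\le p-2$, none of these numbers is
congruent to $j+\frac12$ modulo $p$.
\end{proof}

\begin{lemma}\label{lem:close}
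If there is a loose $(p,\delta)$-disc, then there is an arrangement with $2p$
arcs and depth at least $2\delta+p$.
\end{lemma}

\begin{proof}
Use Construction~\ref{con:ring} with $\alpha=p-\frac14$ and $\beta=p+\frac14$.
Then each new arc crosses each old arc exactly once. For odd $j$, four
consecutive gaps on the circle $y=1$ are as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
\text{gap}&(j-\frac14,j+\frac14)&(j+\frac14,j+\frac12)&(j+\frac12,j+\frac32)
&(j+\frac32,j+\frac74)\\ \hline
\xi-\eta&p&p-1&p&p+1\\
\text{height}&\delta+p&\delta+p-1&\delta+p&\delta+p-1
\end{array}
\]
Enlarge the annulus slightly and continue the new arcs vertically. For each odd
$j$, prolong the old arcs at $j+\frac12$ and $j+\frac32$ until they end in a
common joint. These two arcs bound a low gap of the given disc, so by looseness
they have no other common point. The joint closes off the third gap in the table
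and merges the second with the fourth, which have the same height.

Now only the $p$ new arcs reach the boundary. The gaps between them have heights
$\delta+p$ and $\delta+p-1$, alternately. Two new arcs share a joint exactly
when they bound a gap of height $\delta+p$.

Take a second copy of the given disc, and replace each of its heights $g$ with
$2\delta+p-g$. Its low gaps then have height $\delta+p$, and its high gaps have
height $\delta+p-1$. Glue it to the boundary so that heights match, and
concatenate each of its arcs with the new arc that it touches. Two new arcs that
share a joint are continued by the arcs bounding a low gap, which are disjoint.
So any two of the resulting $2p$ arcs in $\Sph^2$ still meet at most once. All
endpoints are joints, and the union is connected. Thus we have an arrangement,
with a height function that takes the values $0$ and $2\delta+p$.
\end{proof}

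\begin{proposition}\label{prop:arr}
There is an arrangement with $128$ arcs and depth at least $176$.
\end{proposition}

\begin{proof}
Start with the $(2,0)$-disc and apply Lemma~\ref{lem:double} with
$s=1,3,7,15,30$. The discs obtained have parameters
\[
(4,1),\quad(8,4),\quad(16,11),\quad(32,26),\quad(64,56),
\]
and the last one is loose. Lemma~\ref{lem:close} gives $128$ arcs and depth at
least $2\cdot56+64=176$.
\end{proof}

\subsection{Iterating the construction}

Put $\kappa=\log176/\log128=1.0656\ldots$. Since $176/128=11/8$ and
$(11/8)^{16}>128$, we have $\kappa>17/16$.

\begin{theorem}\label{thm:long}
There is a constant $c>0$ such that, for all sufficiently large $n$, some PL
sphere with $n$ vertices and of dimension $O(n^{1/7})$ has diameter at least
$cn^{\kappa}\ge n^{17/16}$.
\end{theorem}

\begin{proof}
Let $X_0$ be the boundary of a tetrahedron. Let $X_{j+1}$ be obtained from $X_j$
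by Theorem~\ref{thm:general}, with the arrangement of
Proposition~\ref{prop:arr}. Then $X_j$ has dimension $3\cdot2^j-1$ and diameter
at least $176^j$. Its number $n_j$ of vertices satisfies
\[
n_{j+1}\le128\,n_j+81C\cdot16^j .
\]
Dividing by $128^{j+1}$ and summing a geometric series, we get
$n_j\le C'\,128^j$ for a constant $C'$.

Given $n\ge C'$, choose the largest $j$ with $C'\,128^j\le n$. Stellarly
subdivide facets of $X_j$ until there are exactly $n$ vertices. The diameter is
still at least
\[
176^j=(128^j)^\kappa\ge\Bigl(\frac{n}{128\,C'}\Bigr)^{\kappa},
\]
and the dimension is less than $3\cdot2^j\le3\,(n/C')^{1/7}$.
\end{proof}

\begin{corollary}\label{cor:dstep}
For all sufficiently large $d$ we have $\Hs(2d,d)\ge cd^{\kappa}\ge d^{17/16}$.
\end{corollary}

\begin{proof}
We use the inequality $\Hs(N,D)\le\Hs(2N-2D,N-D)$, proved for polytopes by Klee
and Walkup~\cite{KW} and for spheres in~\cite[Section~2.2]{CS22}. Take the
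sphere with $d$ vertices given by Theorem~\ref{thm:long}, and let $D-1$ be its
dimension. After $D$ stellar subdivisions of facets it has $d+D$ vertices, and
its diameter has not decreased. Hence
$cd^\kappa\le\Hs(d+D,D)\le\Hs(2d,d)$.
\end{proof}

\end{document}
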